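\documentclass[a4paper]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition} \newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\rr{{\mathbb R}}
\def\ee{{\mathbb E}}
\def\su{\subset}
\def\al{\alpha}
\def\ga{\gamma}
\def\de{\delta}
\def\om{\omega}
\def\la{\lambda}
\def\La{\Lambda}
\def\ep{\varepsilon}
\def\si{\sigma}
\def\ka{\kappa}
\def\te{\theta}
\def\phi{\varphi}
\def\diam{{\rm diam}\, }
\def\dim{{\rm dim}\, }
\def\leb{\mathcal{L}}
\def\hau{\mathcal{H}}
\def\fa{\mathcal{A}}
\def\sg{\mathcal{G}}
\def\lkb{\lesssim}

\begin{document}

\title[Besicovitch sets of self-similar sets]{Dimension and measure of Besicovitch sets of self-similar sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

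\keywords{Hausdorff dimension, Besicovitch set, self-similar set, Kakeya maximal function}
\subjclass[2020]{28A78, 28A80, 42B25}

\begin{abstract}
We determine how small a planar set can be if it contains a rotated copy of a given self-similar set $K$ in every direction. If $s=\dim K>0$, the least possible Hausdorff dimension is $\min(2,1+s)$, and such a set can have zero area if and only if $s\leq 1$. No separation condition is assumed. In $\rr^d$ the answer is $\min(d,d-1+s)$, with the same threshold for zero measure, provided that $K$ spans $\rr^d$ and its rotations satisfy a growth condition.
\end{abstract}

\maketitle

\section{Introduction}
\label{introd}

Two classical theorems describe the planar sets that contain a unit segment in every direction: their area can be zero \cite{B}, and their Hausdorff dimension is always $2$ \cite{D}. Both questions make sense for any compact set $K$ in place of the segment. A \emph{$K$-Besicovitch set} is a set containing a translate of every rotated copy of $K$. Turning $K$ about a fixed point produces one of dimension at most $1+\dim K$, and the problem is whether translating the copies can lead to anything smaller. For rectifiable $K$, Chang and Cs\"ornyei \cite{CC} showed that zero area can always be achieved, if a subset of zero length may be omitted from each copy. The dimension is more sensitive to the structure of $K$. Altaf, Cs\"ornyei and H\'era \cite{ACH} proved the lower bound $\min(2-s^2,1/s)$ for a class of Cantor graphs built on Cantor sets of dimension $s$, while Altaf \cite{A} found a nontrivial rectifiable set that has a Besicovitch set of dimension $1$.

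Much less is known for the standard fractals. Suppose first that $K$ lies on a line and has dimension $s$. Then a $K$-Besicovitch set is a Furstenberg set, so its dimension is at least $(3s+1)/2$ by the theorem of Ren and Wang \cite{RW}. This is sharp for general Furstenberg sets, but it takes no account of the fact that all the lines carry the same pattern. It gives about $1.446$ for the middle third Cantor set, against the upper bound $1+s\approx 1.631$. For the four-corner Cantor set it gives $5/4$, against the upper bound $2$. Unions of images of an arbitrary set under a family of affine maps are studied in \cite{IM}. For an arbitrary set no growth can be expected from a one-parameter family, as a union of concentric circles shows. On the line, Hochman \cite{H} proved that a family of similarities of positive dimension increases the dimension of a porous set of positive dimension by some small amount. The intersection of two rotated Sierpi\'nski gaskets was recently analysed for almost every angle in \cite{N}. As far as we know, it has not been decided whether a null set can contain a copy of the gasket, or of the von Koch curve, in every direction.

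In this paper we answer both questions for every self-similar set $K$ in the plane. If $s=\dim K>0$, then the least dimension of a $K$-Besicovitch set is exactly $\min(2,1+s)$, and a $K$-Besicovitch set of zero area exists exactly when $s\leq 1$. In particular, Besicovitch's phenomenon does not occur for the gasket or for the von Koch curve. We also obtain the sharp dimension bound for an arbitrary Borel set of directions, and the corresponding theorem in $\rr^d$. For $d\geq 3$ our result does not cover all self-similar sets. We need a growth condition on the rotations that define $K$, and we need $K$ not to lie in a hyperplane. Without the second assumption the problem would include the Kakeya conjecture.

Our starting point is the main idea of \cite{ACH}. There, two copies whose angles differ by $\te$ are compared by cutting the expansion of a point into large and small digits, at a place dictated by $\te$. The rotation acts as a shear, which turns digits into a displacement that can be detected at the resolution $\de$. The resulting intersection counts are then used in the $L^2$ argument of C\'ordoba \cite{Co}. We use the same cut, but we average over the digits of size about $\de/\te$ instead of counting the worst case. One second moment computation shows that this makes copies at angular distance $\te$ slightly incoherent. The gain is too weak to be of use in $L^2$, but in $L^p$ with $p$ close to $1$ it pays for adding the copies up, and it can be repeated at every angular scale. The induction on scales is modelled on decoupling theory \cite{W, BD}. Only a sparse set of digits is spent in this way, and the remaining digits contribute their full dimension. Splitting a self-similar measure into a sparse and a dense factor is an idea of Shmerkin \cite{S}, and the passage to a subsystem with a common linear part follows Peres and Shmerkin \cite{PS}.

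Section \ref{setup} describes the sets that we consider and states our results, Theorems \ref{dimb} and \ref{general}. The heart of the paper is Section \ref{main}, where we prove a maximal inequality, Proposition \ref{maxi}, and deduce the statement about positive measure. Section \ref{cover} derives the dimension bound by a covering argument and shows that the results are sharp.

\subsection{Notation}
We write $\leb$ for Lebesgue outer measure, $\hau^s$ for Hausdorff measure and $\dim$ for Hausdorff dimension. The closed ball of center $x$ and radius $r$ is $B(x,r)$, and $U(r)$ is the $r$-neighborhood of $U$. Spaces of linear maps carry the operator norm, and $A^T$ is the transpose of $A$. The image of a measure $\mu$ under a map $g$ is $g\mu$. We put $e(t)=e^{2\pi i t}$, and $\ee$ denotes expectation. The notation $x\lkb y$ means $x\leq Cy$, where $C$ may depend on the fixed data but not on the scales or the functions involved. If $x\lkb y$ and $y\lkb x$, we write $x\approx y$. Throughout, $d\geq 2$ and
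$$b=\dim SO(d-1)=\frac{(d-1)(d-2)}{2}.$$
In the plane, $b=0$.

\section{The setup and our main result}
\label{setup}

\subsection{Self-similar sets}
Let $f_1,\dots,f_N$ be contracting similarities of a Euclidean space, and let $K$ be the nonempty compact set with $K=\bigcup_i f_i(K)$. For a word $w=i_1\dots i_n$ we write
$$f_w(x)=f_{i_1}\circ\dots\circ f_{i_n}(x)=L_wx+v_w,$$
and we denote the smallest ratio of the maps $f_i$ by $\rho_{\min}$. We call $K$ \emph{tame} if the maps can be chosen so that the number of distinct linear parts $L_w$, over all words of length at most $n$, is $e^{o(n)}$. We will use the following facts.

\begin{enumerate}[i)]
\item If $s=\dim K$, then $K$ has box dimension $s$ and $\hau^s(K)<\infty$, see \cite[Corollary 3.3]{Fa}. If $K$ has at least two points, then $s>0$, because $K$ contains two disjoint sets of the form $f_w(K)$.

\item $K$ is tame if the orthogonal parts of the $f_i$ commute or generate a finite group. Indeed, the number of linear parts is then polynomial in $n$.

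\item Every self-similar set in $\rr$ or $\rr^2$ is tame. In the plane, the orthogonal part of $f_i$ is $z\mapsto e^{i\te_i}z$ or $z\mapsto e^{i\te_i}\bar z$. That of a word of length at most $n$ has the same form, with an angle $\sum n_i\te_i$ where the $n_i$ are integers and $|n_i|\leq n$.
\end{enumerate}

\subsection{Digit sums}
\label{digits}
Let $L$ be a linear similarity of $\rr^k$ with ratio $\rho\in(0,1)$, and let $D\su\rr^k$ be a finite set such that $D-D$ spans $\rr^k$. Let $y_0,y_1,\dots$ be independent and uniformly distributed on $D$. We call
\begin{equation}
\label{defy}
Y=\sum_{j=0}^\infty L^jy_j
\end{equation}
a \emph{spanning digit sum}. The dimension of its distribution may be arbitrarily small. We say that a compactly supported probability measure $\nu$ is \emph{$\si$-Frostman} if $\nu(B(x,r))\lkb r^\si$ for all $x$ and $r>0$.

\begin{lemma}
\label{split}
Let $K\su\rr^k$ be a tame self-similar set whose affine span is $\rr^k$, and let $0<\si<\dim K$. Then there are a spanning digit sum, with distribution $\mu'$, and a $\si$-Frostman measure $\mu''$ such that $\mu'*\mu''$ is supported on $K$.
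\end{lemma}

\begin{proof}
Let $V$ be the span of the vectors $v_w-v_{w'}$, taken over all pairs of nonempty words with $L_w=L_{w'}$. Prefixing a letter to both words shows that $V$ is invariant under every $L_i$. Hence so is $V^\perp$. Let $\pi$ be the orthogonal projection onto $V^\perp$. Then $\pi K$ is self-similar, and $\pi f_w(x)=L_w\pi x+\pi v_w$ depends on $w$ only through $L_w$. So $\pi K$ is covered by $e^{o(n)}$ sets whose diameters are exponentially small in $n$. Thus $\dim\pi K=0$, and $\pi K$ is a point. This means that $V=\rr^k$.

We can therefore choose pairs $(w_1,w_1'),\dots,(w_k,w_k')$ one after the other, with $L_{w_j}=L_{w_j'}$, so that the vectors $L_{w_1}\cdots L_{w_{j-1}}(v_{w_j}-v_{w_j'})$ are linearly independent. The words $u_1\dots u_k$ with $u_j\in\{w_j,w_j'\}$ have a common linear part $L'$, of ratio $\rho'$ say. Their translation parts form a set $D$ such that $D-D$ spans $\rr^k$.

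Now fix $\si<\si_2<\si_1<\dim K$, and put $\Delta=\diam K$. For small $r$ there are at least $r^{-\si_1}$ points of $K$ that are $5r\Delta$-separated. Each of them lies in a set $f_w(K)$ where the ratio of $f_w$ is in $(\rho_{\min}r,r]$. These words have length $O(\log(1/r))$. By tameness, at least $r^{-\si_2}$ of them share one linear part $L''$. Their translation parts form a $3r\Delta$-separated set $D''$ of diameter at most $\Delta$.

Put $L=L'L''$. For $v\in D$ and $v''\in D''$, the map $x\mapsto Lx+v+L'v''$ is of the form $f_w$. Hence $K$ contains every sum
$$\sum_j L^jv_j+\sum_jL^jL'v_j'',\qquad v_j\in D,\ v_j''\in D''.$$
Let $\mu'$ and $\mu''$ be the distributions of the two sums when all digits are independent and uniform. The ratio $\rho$ of $L$ lies in $(\rho'\rho_{\min}r,\rho'r]$, and we may assume $\rho\leq1/2$. The support of $\mu''$ has diameter at most $2\Delta$. So its first level pieces have diameter at most $2\rho'r\Delta$, while they are translates of each other by at least $3\rho'r\Delta$. They are therefore disjoint, and $\mu''$ is Frostman with exponent $\log(\#D'')/\log(1/\rho)$. This exceeds $\si$ if $r$ is small.
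\end{proof}

\subsection{Besicovitch sets of self-similar sets}
We say that $E\su\rr^d$ is a $K$-Besicovitch set if it contains a translate of $gK$ for every $g\in SO(d)$. No measurability is required of $E$. The following is our main result.

\begin{theorem}
\label{dimb}
Let $K\su\rr^d$ be a self-similar set with $s=\dim K>0$. If $d\geq3$, assume that $K$ is tame and does not lie in a hyperplane.
\begin{enumerate}
\item The least Hausdorff dimension of a $K$-Besicovitch set is $\min(d,d-1+s)$.
\item There is a $K$-Besicovitch set of Lebesgue measure zero if and only if $s\leq1$.
\end{enumerate}
\end{theorem}

We prove the lower bounds for more general families of copies. Let
$$\sg=\{tO: t>0,\ O\in SO(d)\}.$$

\begin{theorem}
\label{general}
Let $K$ be as in Theorem \ref{dimb}, and let $\Theta\su\sg$ be a nonempty Borel set. If $d=2$ and $K$ lies on a line, assume that $\Theta\su SO(2)$. Suppose that $E\su\rr^d$ contains a translate of $gK$ for every $g\in\Theta$. Then
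$$\dim E\geq\min(d,\ s+\dim\Theta-b).$$
If $s+\dim\Theta-b>d$, then $\leb(E)>0$.
\end{theorem}

In the plane this reads $\dim E\geq\min(2,s+\dim\Theta)$. It is sharp for every such $K$ and $\Theta$, since $\bigcup_{g\in\Theta}gK$ is a locally Lipschitz image of $\Theta\times K$, and $K$ has box dimension $s$.

\section{Main proof}
\label{main}

Fix a spanning digit sum $Y$ in $\rr^k$, with $L$, $\rho$, $D$ as in Section \ref{digits} and with distribution $\mu'$. Fix also a $\si$-Frostman measure $\mu''$ on $\rr^k$, and put $\mu=\mu'*\mu''$. Let $\ka$ be an $\al$-Frostman measure with compact support in $\sg$, where $\al\geq0$. We work in one of two cases:
\begin{enumerate}[(I)]
\item $k=d$;
\item $k=1$ and $d=2$, the line $\rr^1$ is identified with the first coordinate axis, $\ka$ is supported on $SO(2)$, and $\al\leq1$.
\end{enumerate}

We begin with two simple lemmas. The first is the only second moment computation in the paper.

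\begin{lemma}
\label{phases}
Let $0<c\leq1$, and let $X_1,\dots,X_N$ be complex random variables of modulus $1$ with $|\ee X_n\overline{X_{n'}}|\leq1-c$ for $n\neq n'$. If $1<p\leq2$ and $(p-1)\log N\leq c/2$, then for all complex numbers $a_n$,
$$\ee\Big|\sum_n a_nX_n\Big|^p\leq2^{p-1}\sum_n|a_n|^p.$$
\end{lemma}

\begin{proof}
We may assume $\sum|a_n|=1$. Put $v=1-\max|a_n|$, so that $1-\sum|a_n|^2\geq v$. Expanding the square, we get
$$\ee\Big|\sum_n a_nX_n\Big|^2\leq1-c\Big(1-\sum_n|a_n|^2\Big)\leq e^{-cv}.$$
So the left hand side in the lemma is at most $e^{-cv/2}$. Let $H=-\sum|a_n|\log|a_n|$. Separating the largest weight from the others gives $H\leq\log2+v\log N$. By Jensen's inequality,
$$\sum_n|a_n|^p\geq e^{-(p-1)H}\geq2^{1-p}e^{-cv/2}.\qedhere$$
\end{proof}

The second says that a short translation changes a wave of nearly constant frequency only by a phase.

\begin{lemma}
\label{shift}
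If $F\in L^p(\rr^d)$, $1\leq p\leq2$, and $\widehat F$ is supported in $B(\xi,r)$, then
$$\|F(\cdot-v)-e(-\xi\cdot v)F\|_p\leq C_d\, r|v|\,\|F\|_p\qquad(v\in\rr^d).$$
\end{lemma}

\begin{proof}
Write $F(x)=e(\xi\cdot x)G(x)$. The left hand side is $\|G(\cdot-v)-G\|_p\leq|v|\,\|\nabla G\|_p$, and Bernstein's inequality gives $\|\nabla G\|_p\leq C_dr\|G\|_p$.
\end{proof}

For a bounded continuous function $f$ on $\rr^d$, define the maximal function
$$f^*(g)=\sup_{\om\in\rr^d}\Big|\int f(\om+gy)\,d\mu(y)\Big|.$$
It is lower semicontinuous in $g$. Let $a$ be a smooth even function that equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Define $\psi_j$ by
$$\widehat{\psi_0}(\xi)=a(|\xi|),\qquad\widehat{\psi_j}(\xi)=a(2^{-j}|\xi|)-a(2^{1-j}|\xi|)\quad(j\geq1).$$
Everything will follow from the next estimate.

\begin{prop}
\label{maxi}
For every $\ep>0$ there is $q\in[2,\infty)$ such that for all $j\geq0$ and $f\in L^q(\rr^d)$,
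\begin{equation}
\label{eqmax}
\|(\psi_j*f)^*\|_{L^q(\ka)}\lkb2^{j(d+b-\si-\al+\ep)/q}\,\|f\|_q.
\end{equation}
\end{prop}

To apply it in the setting of Theorem \ref{general}, take $0<\si<s$ and $0\leq\al<\dim\Theta$, or $\al=0$ if $\dim\Theta=0$. Frostman's lemma provides $\ka$ with compact support in $\Theta$. If $K$ spans $\rr^d$, then Lemma \ref{split} provides $\mu$ supported on $K$, and we are in case (I). Otherwise $d=2$ and $K$ spans a line. We move this line to the first axis, which only rotates $\Theta$, and apply Lemma \ref{split} on the line. We are then in case (II). The statement about measure is now immediate, so we give it here. The dimension bound is postponed to Section \ref{cover}.

\begin{proof}[Proof of Theorem \ref{general} for Lebesgue measure]
Suppose that $s+\dim\Theta-b>d$. Choose $\si$, $\al$ and $\ep$ so that the exponent in \eqref{eqmax} is negative. Summing over $j$, we obtain
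$$\|f^*\|_{L^q(\ka)}\lkb\|f\|_q\qquad(f\in C_c^\infty(\rr^d)).$$
Let $U\supset E$ be open, and let $f_n\in C_c^\infty$ be nonnegative functions increasing to $\mathbf 1_U$. Then $f_n^*(g)$ increases to $1$ for every $g\in\Theta$. Hence $1\lkb\leb(U)^{1/q}$ with a constant independent of $U$, and $\leb(E)>0$.
\end{proof}

\begin{remark}
An $L^2$ estimate cannot give Theorem \ref{dimb}, even in the plane. Suppose that $K$ is Ahlfors $s$-regular with $s<1$, and take $1/\de$ copies through a common point. The $\de$-neighborhoods of any two of them meet in area at least a constant times $\de^2$, while their areas add up to about $\de^{1-s}$. So the Cauchy--Schwarz inequality yields no more than dimension $2s$, which is less than $1+s$. This is why we work with a large $q$, that is, with a dual exponent close to $1$.
\end{remark}

We will deduce Proposition \ref{maxi} from a statement about general families of linear maps. Let $\fa$ be a compact set of linear maps $\rr^k\to\rr^d$, and let $u\in\rr^d$ be a unit vector. We say that $\fa$ is \emph{$(b,C_0)$-transversal in direction $u$} if $\diam\fa\leq C_0$, and for all $A\in\fa$, $r>0$ and $M\geq1$ the set
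\begin{equation}
\label{trans}
\{A'\in\fa:\|A'-A\|\leq Mr,\ |(A'-A)^Tu|\leq r\}
\end{equation}
can be covered by $C_0M^b$ balls of radius $r$. For a measure $\la$ on $\fa$ we put $\la^*(r)=\sup_A\la(B(A,r))$.

\begin{lemma}
\label{dec}
Let $C_0\geq1$ and $\ep>0$. There are $p\in(1,2]$, $\ga\in(0,1)$ and $C<\infty$, depending only on $d$, $L$, $D$, $C_0$ and $\ep$, with the following property. Let $\fa$ be $(b,C_0)$-transversal in direction $u$, let $\la$ be a finite Borel measure on $\fa$, and let $R>0$. Let $(F_A)_{A\in\fa}$ be a measurable family of functions in $L^p(\rr^d)$ whose Fourier transforms are supported in $B(Ru,\ga R)$. Then, with $q=p/(p-1)$,
$$\bigg(\ee\,\Big\|\int F_A(\cdot-AY)\,d\la(A)\Big\|_p^p\bigg)^{1/p}\leq C\Big((1+R)^{b+\ep}\la^*(1/R)\Big)^{1/q}\Big(\int\|F_A\|_p^p\,d\la\Big)^{1/p}.$$
\end{lemma}

We prove the lemma first.

\begin{proof}[Proof of Lemma \ref{dec}]
Choose $c_1\in(0,1]$ with $c_1\,\diam D\leq1/2$. If $0<|\zeta|\leq c_1$, then there are $v,v'\in D$ with $0<|\zeta\cdot(v-v')|\leq1/2$, and so $|\ee\,e(\zeta\cdot y_0)|<1$. By compactness there is $c_0\in(0,1]$ such that
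\begin{equation}
\label{onedigit}
|\ee\,e(\zeta\cdot y_0)|\leq1-c_0\qquad\text{whenever }\rho c_1\leq|\zeta|\leq c_1.
\end{equation}
We will choose a small $\eta\in(0,\rho c_1]$ and then a large integer $m$. Put
$$M=\rho^{-m},\qquad\ga=\frac1M,\qquad p=1+\frac{c_0}{2(kd+1)\log M}.$$
The constants $C_1,\dots,C_4$ below do not depend on $\eta$ or $m$.

For $i\geq0$ we pair an angular scale with a set of large digits, by setting
$$r_i=\frac{\eta M^i}{R},\qquad Y_i=\sum_{0\leq j<im}L^jy_j.$$
Let $\La_i$ be the least constant such that
\begin{equation}
\label{defla}
\bigg(\ee\,\Big\|\int_QF_A(\cdot-AY_i)\,d\la(A)\Big\|_p^p\bigg)^{1/p}\leq\La_i\Big(\int_Q\|F_A\|_p^p\,d\la\Big)^{1/p}
\end{equation}
for all Borel sets $Q\su\fa$ of diameter at most $r_i$ and all families $(F_A)$ as in the lemma. By the inequalities of Minkowski and H\"older, each $\La_i$ is finite, and
\begin{equation}
\label{base}
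\La_0\leq\la^*(1/R)^{1/q}.
\end{equation}
Our aim is to show that
\begin{equation}
\label{step}
\La_i\leq M^{(b+\ep)/q}\La_{i-1}\qquad(i\geq1).
\end{equation}

Fix $i\geq1$, a set $Q$ of diameter at most $r_i$, and a family with $\int_Q\|F_A\|_p^p\,d\la=1$. Write $Y_i=Y_{i-1}+W$. The block $W$ is independent of $Y_{i-1}$, and $|W|\leq C_1M^{1-i}$. Let $A_1,\dots,A_N$ be a maximal $r_{i-1}/2$-separated subset of $Q$, and partition $Q$ into Borel sets $Q_n\su B(A_n,r_{i-1}/2)$. The linear maps form a space of dimension $kd$, so $N\leq C_2M^{kd}$. We require $M\geq\max(3,C_2)$. Then $p\leq2$ and
\begin{equation}
\label{nsmall}
(p-1)\log N\leq c_0/2,\qquad N^{1/q}\leq2.
\end{equation}
Define the random phases
$$X_n=e\big(-Ru\cdot(A_n-A_1)W\big),\qquad n=1,\dots,N.$$

\begin{claim}
\label{colour}
The indices $1,\dots,N$ can be divided into at most $\chi=C_3\eta^{-kd}M^b$ classes so that $|\ee X_n\overline{X_{n'}}|\leq1-c_0$ for distinct $n,n'$ in the same class.
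\end{claim}

\begin{proof}[Proof of Claim \ref{colour}]
Put $r=(c_1/\eta)r_{i-1}$, and call $n$ and $n'$ adjacent if $|(A_n-A_{n'})^Tu|\leq r$. We have $r\geq r_{i-1}$, and so $\|A_n-A_{n'}\|\leq Mr$. By transversality, the maps $A_{n'}$ adjacent to a given $A_n$ lie in $C_0M^b$ balls of radius $r$. Each such ball contains $O(\eta^{-kd})$ of the maps $A_{n'}$. A greedy coloring therefore gives at most $\chi$ classes, none of which contains two distinct adjacent indices.

Suppose that $n$ and $n'$ are not adjacent, and put $\zeta=R(A_n-A_{n'})^Tu$. Then $c_1M^{i-1}<|\zeta|\leq\eta M^i$, so
$$|\zeta|\rho^{(i-1)m}>c_1,\qquad|\zeta|\rho^{im-1}\leq\eta/\rho\leq c_1.$$
Hence there is $j$ with $(i-1)m\leq j<im$ and $\rho c_1\leq|\zeta|\rho^j\leq c_1$. The digit $y_j$ occurs in $W$, and $|(L^j)^T\zeta|=|\zeta|\rho^j$. By independence and \eqref{onedigit},
$$|\ee X_n\overline{X_{n'}}|=|\ee\,e(\zeta\cdot W)|\leq\big|\ee\,e\big((L^j)^T\zeta\cdot y_j\big)\big|\leq1-c_0.\qedhere$$
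\end{proof}

\begin{claim}
\label{error}
For $A\in Q_n$ and every value of $W$ we have
$$F_A\big(\cdot-(A-A_1)W\big)=X_nF_A+H_{A,W},$$
where $\widehat{H_{A,W}}$ is supported in $B(Ru,\ga R)$ and $\|H_{A,W}\|_p\leq C_4\eta\|F_A\|_p$.
\end{claim}

\begin{proof}[Proof of Claim \ref{error}]
The statement about the support is clear. Put $v=(A-A_1)W$. Then $|v|\leq C_1\eta M/R$. By Lemma \ref{shift}, replacing $F_A(\cdot-v)$ by $e(-Ru\cdot v)F_A$ causes an error of norm at most $C_dC_1\eta\|F_A\|_p$. Moreover,
$$|e(-Ru\cdot v)-X_n|\leq2\pi R\,\|A-A_n\|\,|W|\leq\pi C_1\eta.\qedhere$$
\end{proof}

Translating the variable $z$ by $A_1W$ does not change the left hand side of \eqref{defla}. After this translation, Claim \ref{error} turns the function inside the norm into
\begin{equation}
\label{twosums}
\sum_nX_nG_n(z)+\sum_n\int_{Q_n}H_{A,W}(z-AY_{i-1})\,d\la(A),
\end{equation}
where $G_n(z)=\int_{Q_n}F_A(z-AY_{i-1})\,d\la(A)$.

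The $G_n$ do not depend on $W$. Fix $z$ and $Y_{i-1}$, use H\"older's inequality across the classes of Claim \ref{colour}, and use Lemma \ref{phases} inside each class. This is permitted by \eqref{nsmall}, and it gives
$$\ee_W\Big|\sum_nX_nG_n(z)\Big|^p\leq(2\chi)^{p-1}\sum_n|G_n(z)|^p.$$
Each $Q_n$ has diameter at most $r_{i-1}$. Integrating in $z$ and $Y_{i-1}$, we see that the first sum in \eqref{twosums} has norm at most $(2\chi)^{1/q}\La_{i-1}$. For the second sum we fix $W$, use H\"older's inequality in $n$, and apply the definition of $\La_{i-1}$ to the family $(H_{A,W})$. Its norm is at most $N^{1/q}C_4\eta\La_{i-1}\leq2C_4\eta\La_{i-1}$. Taking $C_3\geq1$, we conclude that
$$\La_i\leq\Big(2C_3\eta^{-kd}M^b(1+2C_4\eta)^q\Big)^{1/q}\La_{i-1}.$$

It remains to choose the parameters. Since $q\leq4(kd+1)c_0^{-1}\log M$, we have
$$(1+2C_4\eta)^q\leq M^{8C_4(kd+1)\eta/c_0}.$$
Fix $\eta$ so small that this exponent is at most $\ep/2$. Then take $m$ so large that also $2C_3\eta^{-kd}\leq M^{\ep/2}$. This proves \eqref{step}.

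Finally, let $i\geq0$ be the least integer with $r_i\geq C_0$, so that $M^i\lkb1+R$. Condition on the small digits $Y-Y_i$, and apply \eqref{defla} with $Q=\fa$ to the family $F_A(\cdot-A(Y-Y_i))$. By \eqref{base} and \eqref{step}, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{maxi}]
For $j=0$ it suffices to note that $\|\psi_0*f\|_\infty\lkb\|f\|_q$. Let $j\geq1$ and $R=2^j$. The exponents $p$ and $q$ will be those of Lemma \ref{dec}. Since $\psi_j*f$ is continuous, the supremum defining $(\psi_j*f)^*$ may be taken over a countable set. So it is attained up to a factor $2$ by a Borel function $\om(g)$. By duality, it is enough to prove that for $h\in L^p(\ka)$,
\begin{equation}
\label{dual}
\Big\|\int h(g)\,(\psi_j*g\mu)(\cdot-\om(g))\,d\ka(g)\Big\|_p\lkb R^{(d+b-\si-\al+\ep)/q}\|h\|_{L^p(\ka)}.
\end{equation}
For any kernel $\psi$ we have
\begin{equation}
\label{expect}
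(\psi*g\mu)(z)=\ee\,(\psi*g\mu'')(z-gY).
\end{equation}
By Jensen's inequality, this expectation may be taken outside the $L^p$ norm.

\medskip
\emph{Case (I).} We check that the support $\fa$ of $\ka$ is $(b,C_0)$-transversal in every direction $u$, with one constant $C_0$. Let $A=tO$, and let $A'=t'O'$ belong to the set \eqref{trans}. Since $t,t'\approx1$, we have $|t-t'|\leq r$ and $|O'^Tu-O^Tu|\lkb r$. There is a rotation $P$ with $\|P-I\|\lkb r$ and $(O'P)^Tu=O^Tu$. Hence $A'$ is within distance $O(r)$ of
$$\{tO'':O''\in SO(d),\ O''^Tu=O^Tu\}.$$
This set is a similar copy of the compact $b$-dimensional manifold $SO(d-1)$. Its part within distance $O(Mr)$ of $A$ is covered by $O(M^b)$ balls of radius $r$, and the same then holds for \eqref{trans}.

Take $p$ and $\ga$ from Lemma \ref{dec}. By a partition of unity, $\psi_j$ is a sum of $O(1)$ kernels $\psi$ of the following kind. Each is an $L^1$-normalized dilate of a fixed Schwartz function, and $\widehat\psi$ is supported in a ball $B(R'u,\ga R')$ with $|u|=1$ and $R'\approx R$. For such a kernel, $\|\psi*g\mu''\|_1\lkb1$, and the Frostman condition gives $\|\psi*g\mu''\|_\infty\lkb R^{d-\si}$. Therefore the functions
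$$F_g=h(g)\,(\psi*g\mu'')(\cdot-\om(g))$$
satisfy $\|F_g\|_p\lkb R^{(d-\si)/q}|h(g)|$. Since $\ka^*(1/R')\lkb R^{-\al}$, \eqref{expect} and Lemma \ref{dec} give \eqref{dual}.

\medskip
\emph{Case (II).} Here transversality fails when the frequency is nearly parallel to the line carrying the copy. We restore it by the usual decomposition into sectors, followed by a rescaling. Identify a rotation with its angle $\te$. Put $e_\te=(\cos\te,\sin\te)$, and let $\mu''_\te$ be the image of $\mu''$ under $y\mapsto ye_\te$.

Let $\phi_0$ be the power of $2$ in $[R^{-1/2},2R^{-1/2})$, and let $\phi$ run over the powers of $2$ in $[\phi_0,2]$. Put $a_{\phi_0}(t)=a(t/(\phi_0R))$, and $a_\phi(t)=a(t/(\phi R))-a(2t/(\phi R))$ for $\phi>\phi_0$. Define the kernels $k_{\te,\phi}$ by
$$\widehat{k_{\te,\phi}}(\xi)=a\Big(\frac{\xi\cdot e_\te}{2R}\Big)\,a_\phi(\xi\cdot e_\te^\perp).$$
Then $\psi_j=\sum_\phi\psi_j*k_{\te,\phi}$ for every $\te$. The function $k_{\te,\phi}*\mu''_\te$ is the product of a smoothing of $\mu''$ at scale $1/R$ in the direction $e_\te$ and a bump of width $1/(\phi R)$ in the direction $e_\te^\perp$. Hence
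\begin{equation}
\label{kernel}
\|k_{\te,\phi}*\mu''_\te\|_p\lkb(R^{2-\si}\phi)^{1/q}.
\end{equation}

We will apply Lemma \ref{dec} with $\ep/2$ and with an absolute constant $C_0$. Let $p$ and $\ga$ be the resulting parameters, and put $\ga'=\ga/10$. Fix $\phi$. A partition of unity in polar coordinates gives $\psi_j=\sum_S\psi_S$, where $\|\psi_S\|_1\lkb1$ and $\widehat{\psi_S}$ is supported in a rectangle $S$. The rectangle $S$ is centered at a point $R'e_{\te_S}$ with $R/2\leq R'\leq2R$. Its half-sides are $\ga'R$ in the direction $e_{\te_S}$ and $\ga'\phi R$ in the perpendicular direction. The doubled rectangles $2S$ have bounded overlap. Put
$$F_{\te,S}=h(\te)\,(\psi_S*k_{\te,\phi}*\mu''_\te)(\cdot-\om(\te)),\qquad G_S=\ee\int F_{\te,S}(\cdot-Ye_\te)\,d\ka(\te).$$
By \eqref{expect}, the function to be estimated in \eqref{dual} is the sum of the $G_S$ over all $\phi$ and $S$. For $\phi>\phi_0$, comparing Fourier supports shows that $F_{\te,S}=0$ unless $\te$ belongs to
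$$I_S=\{\te:\phi/10\leq|\sin(\te-\te_S)|\leq10\phi\}.$$
For $\phi=\phi_0$ the same holds if we drop the lower bound from the definition of $I_S$. For fixed $\phi$, each $\te$ belongs to $O(1)$ of the sets $I_S$.

\begin{claim}
\label{sector}
We have $\|G_S\|_p\lkb\big(R^{\ep/2}(\phi R)^{-\al}R^{2-\si}\phi\big)^{1/q}\|h\mathbf 1_{I_S}\|_{L^p(\ka)}$.
\end{claim}

\begin{proof}[Proof of Claim \ref{sector}]
If $\phi=\phi_0$, then $\ka(I_S)\lkb\phi_0^\al\approx(\phi_0R)^{-\al}$. So the claim follows from \eqref{kernel} and the inequalities of Minkowski and H\"older.

Let $\phi>\phi_0$, and rotate the coordinates so that $\te_S=0$. Then $I_S$ is the union of four arcs, one in each quadrant, and it suffices to treat one of them, say $I$. Its length is $O(\phi)$, and $|\cos\te-\cos\te'|\approx\phi|\te-\te'|$ on $I$. Fix $\te_0\in I$, and put
$$T(z_1,z_2)=(\phi^{-2}z_1,\phi^{-1}z_2),\qquad A_\te=T(e_\te-e_{\te_0}),\qquad u=(1,0).$$
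We regard the vector $A_\te$ as a linear map $\rr\to\rr^2$. For $\te,\te'\in I$ we have
$$|A_\te-A_{\te'}|\approx|\te-\te'|/\phi\approx|(A_\te-A_{\te'})\cdot u|,$$
with absolute constants. Hence $\{A_\te:\te\in I\}$ is $(0,C_0)$-transversal in direction $u$ for an absolute constant $C_0$.

Put $\widetilde R=\phi^2R'$ and $\widetilde F_\te=F_{\te,S}\circ T^{-1}$. The Fourier transform of $\widetilde F_\te$ is supported in $T^{-1}S\su B(\widetilde Ru,\ga\widetilde R)$, and
$$F_{\te,S}(z+Ye_{\te_0}-Ye_\te)=\widetilde F_\te(Tz-A_\te Y).$$
The image $\la$ of $\ka|_I$ under $\te\mapsto A_\te$ satisfies $\la^*(1/\widetilde R)\lkb(\phi/\widetilde R)^\al\approx(\phi R)^{-\al}$. Now apply Lemma \ref{dec}, noting that $\widetilde R\lkb R$. The Jacobian of $T$ cancels from the two sides, and \eqref{kernel} gives the claim.
\end{proof}

For fixed $\phi$, we have
$$\Big\|\sum_SG_S\Big\|_p\lkb\Big(\sum_S\|G_S\|_p^p\Big)^{1/p}.$$
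To see this, take kernels $\Psi_S$ with $\|\Psi_S\|_1\lkb1$ whose Fourier transforms equal $1$ on $S$ and vanish outside $2S$. The map $(G_S)\mapsto\sum\Psi_S*G_S$ is bounded from $\ell^1(L^1)$ to $L^1$ by the triangle inequality, and from $\ell^2(L^2)$ to $L^2$ by Plancherel's theorem. Interpolation gives the stated bound.

Since $\al\leq1$, we have $\phi^{1-\al}\lkb1$. So by Claim \ref{sector} and the bounded overlap of the sets $I_S$, each $\phi$ contributes at most a constant times
$$R^{(2-\si-\al+\ep/2)/q}\|h\|_{L^p(\ka)}.$$
There are $O(\log R)$ values of $\phi$, and \eqref{dual} follows.
\end{proof}

\section{Proof of Theorems \ref{dimb} and \ref{general} from Proposition \ref{maxi}}
\label{cover}

The dimension bound follows by the usual grouping of a cover according to scale.

\begin{proof}[Proof of Theorem \ref{general} for Hausdorff dimension]
Suppose to the contrary that
$$\dim E<\tau'<\tau<\min(d,s+\dim\Theta-b).$$
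Choose $\si$, $\al$ and $\ep$ with $\si+\al-b-\ep\geq\tau$, and take $\mu$ and $\ka$ as described after Proposition \ref{maxi}. Let $f\in L^1\cap L^\infty$, and suppose that $\widehat f$ is supported in $B(0,2^i)$, where $i\geq0$. Then $f=\sum_{j\leq i}\psi_j*f$. Since $\tau<d$, \eqref{eqmax} gives
\begin{equation}
\label{low}
\|f^*\|_{L^q(\ka)}\lkb2^{i(d-\tau)/q}\|f\|_q.
\end{equation}

Let $i_0$ be large. Cover $E$ by balls $B(x_n,r_n)$ with $0<r_n\leq2^{-i_0}$ and $\sum r_n^{\tau'}\leq1$. For $i\geq i_0$, let $U_i$ be the union of the balls with $2^{-i-1}<r_n\leq2^{-i}$. There are $O(2^{i\tau'})$ such balls. Fix a nonnegative Schwartz function $\Phi$ such that $\widehat\Phi$ is supported in $B(0,1)$ and $\int_{B(0,1)}\Phi\geq1$, and put
$$h_i=2^{id}\Phi(2^i\,\cdot)*\mathbf 1_{U_i(2^{-i})}.$$
Then $h_i\geq\mathbf 1_{U_i}$ and $\|h_i\|_q^q\lkb2^{i(\tau'-d)}$. For each $g\in\Theta$, some translate of $g\mu$ is supported in $\bigcup_iU_i$. Hence $\sum_ih_i^*(g)\geq1$. By \eqref{low},
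$$1\leq\sum_{i\geq i_0}\|h_i^*\|_{L^q(\ka)}\lkb\sum_{i\geq i_0}2^{-i(\tau-\tau')/q},$$
which is false for large $i_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dimb}]
We have $\dim SO(d)-b=d-1$. So Theorem \ref{general} with $\Theta=SO(d)$ shows that every $K$-Besicovitch set has dimension at least $\min(d,d-1+s)$, and has positive outer measure if $s>1$.

For the examples, fix $x_0\in\rr^d$ and put
$$\Delta(x_0)=\{|x-x_0|:x\in K\},\qquad E(x_0)=\{z\in\rr^d:|z|\in\Delta(x_0)\}.$$
The set $E(x_0)$ contains $g(K-x_0)$ for every $g\in SO(d)$, so it is a $K$-Besicovitch set. It is a Lipschitz image of $K\times S^{d-1}$, and so its dimension is at most $s+d-1$. This proves (1). Moreover, $E(x_0)$ is a null set whenever $\hau^1(\Delta(x_0))=0$. This settles (2) if $\hau^1(K)=0$, and in particular if $s<1$.

It remains to consider the case $s=1$ and $0<\hau^1(K)<\infty$. If $K$ lies on a line, then $d=2$, and a dilate of the null set of Besicovitch \cite{B} is a $K$-Besicovitch set. Otherwise we use the following claim.

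\begin{claim}
\label{unrect}
If $K$ does not lie on a line and $0<\hau^1(K)<\infty$, then $\hau^1(\Delta(x_0))=0$ for some $x_0$.
\end{claim}

\begin{proof}[Proof of Claim \ref{unrect}]
Every set $f_w(K)$ has positive length, so the support of $\hau^1|_K$ is $K$. By compactness there is $c>0$ such that $\hau^1(K\setminus\ell(c))\geq c$ for every line $\ell$. Let $x\in K$ and let $r$ be small. Choose a set $f_w(K)$ containing $x$, where the ratio of $f_w$ is in $(\rho_{\min}r,r]$. Then for every line $\ell$,
$$\hau^1\big(K\cap B(x,r\,\diam K)\setminus\ell(c\rho_{\min}r)\big)\geq c\rho_{\min}r.$$
Thus $K$ has no approximate tangent line at any of its points, and so it is purely $1$-unrectifiable \cite[Corollary 15.20]{M}.

The set $\{(x,|x|^2):x\in K\}\su\rr^{d+1}$ is a bi-Lipschitz image of $K$, so it is also purely $1$-unrectifiable and of finite length. By the Besicovitch--Federer theorem \cite[Theorem 18.1]{M}, its projection to almost every line has length zero. Choose such a line with a direction vector of the form $(-2x_0,1)$. Then $\{|x|^2-2x\cdot x_0:x\in K\}$ has length zero, and therefore so does $\Delta(x_0)$.
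\end{proof}

For this $x_0$ the set $E(x_0)$ is null, which completes the proof of (2).
\end{proof}

\end{document}
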